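\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\avg}[1]{\langle#1\rangle}

\begin{document}

\title{Nonlinear Bernstein waves for the Vlasov--Poisson equations\\ in a uniform magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
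\maketitle

\begin{abstract}
We construct exact traveling waves of the nonlinear Vlasov--Poisson equations that propagate across a uniform magnetic field. For every plasma density, every transverse wave vector and every cyclotron harmonic, the corresponding Bernstein mode of the Maxwellian is the small amplitude limit of such waves. The electric field is smooth. The distribution function is non-negative and Lipschitz, and it converges to the Maxwellian in $W^{1,p}$ for all $p<\infty$. Since no first integral is available for the motion of a particle in the wave, we build the distribution function from a Cantor family of invariant tori of its own field. One explicit function, whose poles are the cyclotron harmonics, determines both the linear frequency and the twist of these tori. The tori and the field are found together by a Nash--Moser iteration, in which velocity averaging compensates for the small divisors.
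\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

This paper concerns the nonlinear Vlasov--Poisson equations for one species of particles in a periodic box, with a neutralizing background and the magnetic field $B_0=(0,0,1)$:
\begin{equation}\label{eq:VP}
\left\{
\begin{array}{l}
\partial_t f+v\cdot\nabla_x f+(-\nabla_x\phi+v\times B_0)\cdot\nabla_v f=0,\\[3pt]
\displaystyle -\Delta_x\phi=\beta\Big(\int_{\R^3}f\,dv-1\Big).
\end{array}
\right.
\end{equation}
The cyclotron frequency and the thermal speed are normalized to one, and $\beta>0$ is the square of the plasma frequency. Let $k\neq0$ be a wave vector of the box that is perpendicular to $B_0$. We look for traveling waves
\[
f=f(\omega t-k\cdot x,v_1,v_2)\,\frac{e^{-v_3^2/2}}{\sqrt{2\pi}},\qquad \phi=\eps\,\Phi(\omega t-k\cdot x).
\]
After a rotation the wave vector is $(k,0,0)$ with $k>0$. From now on $v=(v_1,v_2)$ and $\xi=\omega t-kx_1\in\T=\R/2\pi\Z$. The profiles must solve
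\begin{equation}\label{eq:wave}
\left\{
\begin{array}{l}
(\omega-kv_1)\partial_\xi f+(\eps k\Phi'(\xi)+v_2)\partial_{v_1}f-v_1\partial_{v_2}f=0,\\[3pt]
\displaystyle -\eps k^2\Phi''=\beta\Big(\int_{\R^2}f\,dv-1\Big).
\end{array}
\right.
\end{equation}

In 1958, Bernstein \cite{Be} found that the linearization of \eqref{eq:VP} at a Maxwellian has undamped waves transverse to $B_0$, one between any two consecutive cyclotron harmonics. Bedrossian and Wang \cite{BW} gave a rigorous linear theory. They reduced the dynamics to a scalar equation for the density, and used the poles of its symbol at the harmonics and the simple roots between them to expand each transverse mode in these \emph{Bernstein modes}. Charles, Despr\'es, Rege and Weder \cite{CDRW} later obtained a complete system of eigenfunctions.

Without a magnetic field, the nonlinear traveling waves are those of Bernstein, Greene and Kruskal \cite{BGK}, for which $f$ is a function of the particle energy in the frame of the wave. Lin and Zeng \cite{LZ} showed that such waves accumulate at homogeneous equilibria in $W^{s,p}$ for $s<1+1/p$, in contrast with Landau damping at high regularity \cite{MV}. Recently Franzoi and Roulley \cite{FR} constructed quasi-periodic traveling waves of patch type, again without a magnetic field.

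With a magnetic field, the known exact solutions include the oscillations of a cold plasma \cite{DS} and stationary structures built from the energy and a canonical momentum (see e.g.\ \cite{NBS}). To our knowledge, it has remained open whether the Bernstein modes of a warm plasma have any exact nonlinear counterpart. The ansatz of \cite{BGK} is not available. A particle in a transverse wave is a periodically forced nonlinear oscillator, and this system is a standard example of Hamiltonian chaos \cite{KB}.

Here we show that every Bernstein mode has such a counterpart. To state the result, write
\begin{equation}\label{eq:coord}
v=\sqrt{2I}\,(\cos\theta,-\sin\theta),\qquad \psi=\xi-kv_2,
\end{equation}
and let $J_l$ be the Bessel functions. For $\omega\notin\Z$ and an equilibrium $F(I)$ with $w=-F'$, define
\begin{align}
\chi(I;k,\omega)&=\sum_{l\in\Z}\frac{l\,J_l(k\sqrt{2I})^2}{\omega-l},\qquad
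L_w(k,\omega)=\frac{2\pi\beta}{k^2}\int_0^\infty w(I)\chi(I;k,\omega)\,dI,\label{eq:chi}\\
h_{w,\omega}&=w(I)\sum_{l\in\Z}\frac{l\,J_l(k\sqrt{2I})}{\omega-l}\cos(\psi-l\theta).\label{eq:h}
\end{align}
If $L_w(k,\omega)=1$, then $(h_{w,\omega},\cos\xi)$ solves the linearization of \eqref{eq:wave} at $F$. For the Maxwellian $\mu=e^{-I}/2\pi$ we have $w=\mu$. In this case the relation $L_\mu(k,\omega)=1$ has exactly one root $b_{n,k}$ in $(n,n+1)$ for each $n\geq1$; see Lemma \ref{lem:roots}. Denote by $\bar f$ the average of $f$ in $\xi$.

\begin{theorem}[Nonlinear Bernstein waves]\label{thm:main}
Let $\beta>0$, $k>0$ and $n\geq1$. For all sufficiently small $\eps>0$, there is a solution $(f^\eps,\Phi^\eps,\omega_\eps)$ of \eqref{eq:wave} such that $\Phi^\eps$ is smooth and $f^\eps$ is non-negative, Lipschitz and compactly supported. As $\eps\to0$, the following hold for all $1\leq p<\infty$ and $M\geq0$:
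\begin{itemize}
\item the frequency and the potential converge to those of the Bernstein mode,
\[
\omega_\eps\to b_{n,k},\qquad \Phi^\eps\to\cos\xi\quad\text{in }C^\infty(\T);
\]
\item the distribution function converges to the Maxwellian, and its oscillating part is asymptotic to the Bernstein mode,
\[
f^\eps\to\mu\quad\text{in }W^{1,p}_M,\qquad \frac{f^\eps-\bar f^\eps}{\eps}\to h_{\mu,b_{n,k}}\quad\text{in }L^p_M.
\]
\end{itemize}
\end{theorem}

\begin{remark}
No value of $\beta$, $k$ or $n$ is excluded. In particular, in every periodic box, every $W^{1,p}_M$ neighborhood of the Maxwellian contains time-periodic solutions of \eqref{eq:VP} whose electric field does not converge as $t\to\infty$.
\end{remark}

\begin{remark}
The function $f^\eps$ is locally constant on an open dense set, so it is not $C^1$. We do not know whether smoother waves exist. We do not claim that the waves are stable, that they depend continuously on $\eps$, or that $\bar f^\eps-\mu=O(\eps)$.
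\end{remark}

\begin{remark}
The Maxwellian can be replaced by any equilibrium $F(I)$ of unit mass for which $-F'$ is continuous, positive and $O(e^{-I})$. The proof uses no other property of $\mu$.
\end{remark}

Theorem \ref{thm:main} is deduced from a result at fixed frequency. Write $\chi_m=\chi(\,\cdot\,;mk,m\omega)$ and $\chi=\chi_1$. We call a triple $(\omega,S,w)$ \emph{admissible} if:
\begin{itemize}
\item[(A1)] $\omega>1$, and for some $0<\gamma\leq1/4$ we have $|m\omega-l|\geq2\gamma(|m|+|l|)^{-1}$ for all $(m,l)\in\Z^2\setminus\{0\}$;
\item[(A2)] $S\subset(0,\infty)$ is a finite union of compact intervals of positive length on which $\chi'''\neq0$, and $w$ is continuous and positive on $S$ and zero elsewhere;
\item[(A3)] $2\pi\int Iw\,dI=1$, $\ L_w(k,\omega)=1$, and $L_w(mk,m\omega)\neq1$ for all $m\geq2$.
\end{itemize}

\begin{theorem}[Waves of prescribed frequency]\label{thm:fixed}
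Let $(\omega,S,w)$ be admissible and let $F(I)=\int_I^\infty w$. For all sufficiently small $\eps>0$, there is a solution $(f^\eps,\Phi^\eps)$ of \eqref{eq:wave} with frequency $\omega$ such that $\Phi^\eps$ is smooth and $f^\eps$ is non-negative, Lipschitz and compactly supported. As $\eps\to0$, for all $1\leq p<\infty$ and $M\geq0$,
\[
\Phi^\eps\to\cos\xi\ \text{ in }C^\infty,\qquad f^\eps\to F\ \text{ in }W^{1,p}_M,\qquad \eps^{-1}(f^\eps-\bar f^\eps)\to h_{w,\omega}\ \text{ in }L^p_M.
\]
\end{theorem}

We start from the structure used in \cite{Be,BW}. All unperturbed particles gyrate at the same frequency, so the response of the plasma is a sum of poles, and the wave frequency is a simple root lying between two of them. We then take $f$ to be a superposition of indicator functions of solid invariant tori. Profiles that are flat across resonances were proposed for magnetohydrostatic equilibria by Grad \cite{Gr}, and Bruno and Laurence \cite{BL} constructed such equilibria with finitely many pressure jumps.

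There are two difficulties. First, the unperturbed motion has no twist. The wave itself shifts the gyration frequency by $\eps^2\chi''(I)/4$, where $\chi$ is the function in the dispersion relation. (In plasma physics this link is due to Cary and Kaufman \cite{CK}.) We place all rotation numbers in this window of width $O(\eps^2)$, where most of them satisfy one Diophantine condition with exponent $\tau=21/20$ and a constant independent of $\eps$. Second, a torus responds to a change of the potential with a loss of $1+\tau$ derivatives, whereas the Poisson equation gains only two. We recover the missing fraction by velocity averaging, in the spirit of \cite{GLPS}, on each torus separately.

\subsection{Notation}

The spaces $L^p_M$ and $W^{1,p}_M$ are taken on $\T\times\R^2$ with the weight $(1+|v|)^M$. For a function on $\T^2$, $\avg{\cdot}$ is its mean, and \emph{even} and \emph{odd} refer to the reflection $(\psi,\theta)\mapsto(-\psi,-\theta)$. The letter $s$ denotes a non-negative integer, and
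\[
\tau=21/20 .
\]
Constants may depend on $\beta$, $k$, the admissible triple and $s$, but never on $\eps$.

Let $\Xi:\T^2\to\T$ be such that $(\psi,\theta)\mapsto(\Xi,\theta)$ is an orientation preserving diffeomorphism. We define the push-forward $\Xi_*y$ by
\[
\int_\T(\Xi_*y)\,g\,d\xi=\int_{\T^2}y\,(g\circ\Xi)\,d\psi\,d\theta\quad\text{for all }g.
\]
Thus $\Xi_*y(\xi)$ is the integral in $\theta$ of $y/\partial_\psi\Xi$ along the curve $\{\Xi=\xi\}$.

\section{Linear theory}

\subsection{Trajectories and invariant tori}

In the coordinates \eqref{eq:coord} we have $d\xi\,dv=d\psi\,d\theta\,dI$, and the characteristics of \eqref{eq:wave} are
\begin{equation}\label{eq:ham}
\frac{d\psi}{dt}=\omega,\qquad\frac{d\theta}{dt}=\partial_IH,\qquad\frac{dI}{dt}=-\partial_\theta H,
\end{equation}
where
\[
H=I+\eps G,\qquad G(\psi,\theta,I)=\Phi\big(\psi-k\sqrt{2I}\sin\theta\big).
\]
The graph $\{I=\eta(\psi,\theta)\}$ of a smooth positive function is invariant if and only if
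\begin{equation}\label{eq:inv}
\omega\,\partial_\psi\eta+\partial_\theta\big[H(\psi,\theta,\eta)\big]=0 .
\end{equation}
The flow is smooth in $(\xi,v)$, so in this case the solid torus $\{I<\eta\}$ is invariant as well.

Set $\Xi[\eta]=\psi-k\sqrt{2\eta}\sin\theta$, and let $\eta=A+\eps y$, with $A>0$ constant, $\avg y=0$ and $\eps y$ small in $C^1$. Testing against a function of $\xi$ shows that the density of the solid torus is
\begin{equation}\label{eq:sigma}
\int_{\R^2}\mathbf 1_{\{I<\eta\}}\,dv=2\pi A+\eps\sigma,\qquad \sigma=\int_0^1\Xi[A+t\eps y]_*\,y\,dt .
\end{equation}
The function $\sigma$ has mean zero. The same test shows that the derivative of $\sigma$ with respect to $y$ in the direction $\dot y$ is $\Xi[\eta]_*\dot y$.

The first lemma computes the leading order response of a torus. Let $D_0=\omega\partial_\psi+\partial_\theta$.

\begin{lemma}\label{lem:response}
Assume (A1). Let $\Phi=\sum_{m\geq1}\Phi_m\cos m\xi$ be smooth, and evaluate $G$ and its derivatives at a constant $I=A>0$. Let $u$ and $y$ be the mean zero solutions of
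\begin{equation}\label{eq:first}
D_0u=G_I,\qquad D_0y=-G_\theta .
\end{equation}
Then $u$ is odd, $y$ is even, and
\begin{align}
\Xi[A]_*y&=2\pi\sum_{m\geq1}\Phi_m\chi_m(A)\cos m\xi,\label{eq:dens}\\
\avg{yG_{II}-u_\theta D_0u}&=\frac14\sum_{m\geq1}\Phi_m^2\,\chi_m''(A).\label{eq:shift}
\end{align}
\end{lemma}

\begin{proof}
Put $g_{ml}(I)=J_l(mk\sqrt{2I})$. By \eqref{eq:JA}, $G=\sum_{m,l}\Phi_mg_{ml}\cos(m\psi-l\theta)$. Hence
\begin{equation}\label{eq:uy}
u=\sum_{m,l}\frac{\Phi_m\,g_{ml}'}{m\omega-l}\sin(m\psi-l\theta),\qquad
y=\sum_{m,l}\frac{\Phi_m\,l\,g_{ml}}{m\omega-l}\cos(m\psi-l\theta).
\end{equation}
Again by \eqref{eq:JA}, $\Xi[A]_*\cos(m\psi-l\theta)=2\pi g_{ml}(A)\cos m\xi$, which gives \eqref{eq:dens}. By orthogonality, the left side of \eqref{eq:shift} equals
\[
\frac12\sum_{m,l}\Phi_m^2\,\frac{l\,\big(g_{ml}g_{ml}''+(g_{ml}')^2\big)}{m\omega-l},
\]
and this is the right side.
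\end{proof}

For $\Phi=\cos\xi$ and $A=I$, the product $wy$ is the function $h_{w,\omega}$ of \eqref{eq:h}. The linearized Poisson equation then reads $L_w(k,\omega)=1$, by \eqref{eq:dens}.

\subsection{Bernstein modes and the choice of background}

The next lemma goes back to \cite{Be}; see also \cite{BW}. We recall its short proof.

\begin{lemma}[Bernstein modes]\label{lem:roots}
For each $n\geq1$, there is a unique $b_{n,k}\in(n,n+1)$ with $L_\mu(k,b_{n,k})=1$.
\end{lemma}

\begin{proof}
Pairing $l$ with $-l$ in \eqref{eq:chi} gives
\[
L_\mu(k,\omega)=\frac{4\pi\beta}{k^2}\sum_{l\geq1}\frac{l^2}{\omega^2-l^2}\int_0^\infty\mu(I)\,J_l(k\sqrt{2I})^2\,dI .
\]
Every integral is positive. Therefore $L_\mu$ decreases strictly from $+\infty$ to $-\infty$ on $(n,n+1)$.
\end{proof}

\begin{lemma}\label{lem:chi}
If $m\omega\notin\Z$, then $\chi_m$ is an entire function of $I$, it is bounded on $[0,\infty)$, and
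\begin{equation}\label{eq:slope}
\chi_m'(0)=\frac{m^2k^2}{m^2\omega^2-1}.
\end{equation}
In particular $\chi_m$ is not a polynomial, so the zeros of $\chi_m'''$ are isolated. Under (A1), we have $\sup_{I\geq0}|\chi_m|\lesssim m^{4/3}$, and hence
\begin{equation}\label{eq:Lm}
|L_w(mk,m\omega)|\lesssim m^{-2/3}\norm w_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
Analyticity follows from \eqref{eq:Jbd}, and boundedness from \eqref{eq:Jsum}. Only $l=\pm1$ contribute to $\chi_m'(0)$, and they give \eqref{eq:slope}. A bounded non-constant function on $[0,\infty)$ is not a polynomial.

For the last claim, the terms with $|m\omega-l|\geq1/2$ satisfy $|l/(m\omega-l)|\lesssim m$, so their sum is $O(m)$. At most one term remains. It has $l\approx m$, and it is $O(m^2\cdot m^{-2/3})$ by (A1) and \eqref{eq:Jbd}.
\end{proof}

Next, we approximate the Maxwellian by admissible backgrounds.

\begin{lemma}\label{lem:background}
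Let $n\geq1$, $1\leq p<\infty$ and $\delta>0$. There is an admissible triple with
\[
|\omega-b_{n,k}|+\norm{e^{I/2}(w-\mu)}_{L^p(0,\infty)}<\delta .
\]
\end{lemma}

\begin{proof}
The functions $I$ and $\chi(I;k,b_{n,k})$ are linearly independent. Fix $w_1,w_2\in C_c(0,\infty)$ such that the $2\times2$ matrix of their integrals against these two functions is invertible.

Let $\omega$ be a quadratic irrational close to $b_{n,k}$, so that (A1) holds. Note that $\chi(I;k,\omega)$ is continuous in $\omega\in(n,n+1)$, uniformly in $I\geq0$. By Lemma \ref{lem:chi}, we can choose $S$ as in (A2) so that $e^{I/2}\mu\mathbf 1_{S^c}$ is as small in $L^p$ as we wish. Then $\mu\mathbf 1_S$ satisfies the two equalities in (A3) up to small errors. We remove these errors by adding a small linear combination of $w_1\mathbf 1_S$ and $w_2\mathbf 1_S$. The resulting $w$ is positive on $S$, because $\mu$ is bounded below on the supports of $w_1$ and $w_2$.

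It remains to arrange the inequalities in (A3). Let $W$ be the space of $\tilde w\in C(S)$ that are orthogonal to $I$ and $\chi$. Adding a small $\tilde w\in W$ to $w$ preserves all the previous properties. By \eqref{eq:Lm}, only finitely many $m$ need to be considered. For each of them, the set
\[
\{\tilde w\in W:\ L_{w+\tilde w}(mk,m\omega)=1\}
\]
is empty, a closed affine hyperplane, or all of $W$. It suffices to exclude the last case.

In that case, $m^{-2}\chi_m=c_1\chi+c_2I$ on $S$, and hence on $[0,\infty)$ by analyticity. Boundedness gives $c_2=0$. Since $L_w(mk,m\omega)=L_w(k,\omega)=1$, we get $c_1=1$. Now \eqref{eq:slope} gives $m^2\omega^2=\omega^2$, which is false for $m\geq2$.
\end{proof}

\subsection{Rotation numbers}

From here until the proof of Theorem \ref{thm:main}, an admissible triple is fixed. Define
\[
\cD=\big\{\alpha\in\R:\ |m\omega-l\alpha|\geq\gamma(|m|+|l|)^{-\tau}\ \text{ for all }(m,l)\in\Z^2\setminus\{0\}\big\}.
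\]
We label the tori by their unperturbed action $j\in S$. In view of \eqref{eq:shift}, we assign to the torus $j$ the gyration frequency
\[
\alpha(j)=1+\eps^2\nu(j),\qquad \nu=\tfrac14\chi'',
\]
and we keep only the labels in the compact set
\[
\cC=\cC_\eps=\{j\in S:\ \alpha(j)\in\cD\}.
\]

\begin{lemma}\label{lem:measure}
For small $\eps$, we have $|S\setminus\cC|\lesssim\eps^{\tau-1}$.
\end{lemma}

\begin{proof}
Let $|\alpha-1|\leq h\leq1/2$ and $\alpha\notin\cD$. Then the inequality defining $\cD$ fails for some coprime pair $(m,l)$. Put $N=|m|+|l|$. We have $|l|\approx N$, and $\alpha$ lies within $CN^{-1-\tau}$ of $m\omega/l$. By (A1),
\[
2\gamma N^{-1}\leq|m\omega-l|\leq\gamma N^{-1}+hN,
\]
so $N^2\geq\gamma/h$.

The points $m\omega/l$ with $R\leq N<2R$ are at least $(2R)^{-2}$ apart. Thus at most $C(1+hR^2)\lesssim hR^2$ of them are relevant. Summing over dyadic $R\gtrsim h^{-1/2}$ gives
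\[
\big|[1-h,1+h]\setminus\cD\big|\lesssim\sum_RhR^{1-\tau}\lesssim h^{1+(\tau-1)/2}.
\]
Take $h=C\eps^2$, and use that $|\alpha'(j)|\gtrsim\eps^2$ on $S$ by (A2).
\end{proof}

\section{Nonlinear waves}

\subsection{Reduction to equations on the tori}

Since $I$ and $\chi$ are linearly independent on $S$, we may fix $w_1,w_2\in C(S)$ such that
\begin{equation}\label{eq:matrix}
\det\begin{pmatrix}\int_Sw_1\chi\,dj&\int_Sw_2\chi\,dj\\[2pt] \int_Sw_1j\,dj&\int_Sw_2j\,dj\end{pmatrix}\neq0 .
\end{equation}
For $\kappa\in\R^2$, set $w_\kappa=w+\kappa_1w_1+\kappa_2w_2$. We look for $f$ in the form
\begin{equation}\label{eq:ansatz}
f=\int_\cC w_\kappa(j)\,\mathbf 1_{\{I<\eta(\psi,\theta,j)\}}\,dj,\qquad\eta=A(j)+\eps y(\psi,\theta,j).
\end{equation}
The two parameters $\kappa$ will be used to keep the mass and the frequency fixed.

We require the flow on the torus $j$ to be conjugate to that of
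\[
D=\omega\partial_\psi+\alpha(j)\partial_\theta
\]
by a map $\Theta(\psi,\theta)=(\psi,\theta+\eps u(\psi,\theta,j))$. Put
\[
q=1+\eps u_\theta,\qquad U=(Du)\circ\Theta^{-1},\qquad\Omega=\alpha+\eps U .
\]
Then $\Theta$ maps the vector field $D$ to $\omega\partial_\psi+\Omega\partial_\theta$, and $Dq=q\,(\Omega_\theta\circ\Theta)$. This gives the two identities
\begin{equation}\label{eq:conj}
q\,\big[\omega Y_\psi+\partial_\theta(\Omega Y)\big]\circ\Theta=D\big(q\,Y\circ\Theta\big),\qquad
\dot U\circ\Theta=q\,D(\dot u/q).
\end{equation}
Here $Y$ is any smooth function, and from now on a dot denotes a first variation. The second identity follows by varying $U\circ\Theta=Du$ and using $\eps U_\theta\circ\Theta=Dq/q$.

The unknown is $z=(u,y,A,\Phi,\kappa)$. The function $u$ is odd, and $y$ is even with mean zero. The potential $\Phi$ is even, and $\Phi-\cos\xi$ contains only the modes $\cos m\xi$ with $m\geq2$. Write $\Xi=\Xi[\eta]$, and evaluate $G$ and its derivatives at $I=\eta$ unless otherwise indicated. Define $\cP=(\cP_1,\dots,\cP_5)$ by
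\begin{align*}
\cP_1&=U-G_I-\avg{U-G_I},\\
\cP_2&=\omega y_\psi+\partial_\theta\big[\Omega y+G-\eps yG_I\big],\\
\cP_3&=\nu(j)+\avg{u_\theta Du}-\Big\langle y\int_0^1G_{II}(\psi,\theta,A+t\eps y)\,dt\Big\rangle,\\
\cP_4&=k^2\Phi''+\beta\int_\cC w_\kappa\,\sigma\,dj,\\
\cP_5&=2\pi\int_\cC w_\kappa A\,dj-1,
\end{align*}
where $\sigma$ is given by \eqref{eq:sigma}. In $\cP_2$, the operator $\partial_\theta$ also acts on $\eta$ inside $G$ and $G_I$. The components $\cP_1$ and $\cP_4$ are even with mean zero, and $\cP_2$ is odd.

These expressions contain no negative power of $\eps$. They are also written in the original angles, rather than after composition with $\Theta$. This makes the linearization exactly solvable away from solutions, a device that goes back to Herman's treatment of invariant tori (see \cite{Bo}).

\begin{lemma}\label{lem:reduction}
If $\cP(z)=0$, then \eqref{eq:ansatz} and $\Phi$ solve \eqref{eq:wave}.
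\end{lemma}

\begin{proof}
We have $\avg U=\avg{qDu}=\eps\avg{u_\theta Du}$. Moreover $\avg{G_I(\psi,\theta,A)}=0$, since $\Phi'$ has mean zero. Therefore, for every $z$,
\begin{equation}\label{eq:defect}
\Omega-1-\eps G_I=\eps\cP_1+\eps^2\cP_3 .
\end{equation}
If $\cP_1=\cP_3=0$, then $\eps\cP_2$ is the left side of \eqref{eq:inv}. So each solid torus in \eqref{eq:ansatz} is invariant, and $f$ is constant along the characteristics. By \eqref{eq:sigma}, the equations $\cP_4=\cP_5=0$ give the Poisson equation.
\end{proof}

We now fix the functional setting. Let $\Lip(\cC)$ be the Banach algebra of Lipschitz functions of $j\in\cC$. We write $\norm\cdot_s$ for the norm of $C^s(\T^2;\Lip(\cC))$. For functions of $\xi$ alone it is the $C^s$ norm, for functions of $j$ alone it is the Lipschitz norm, and for tuples it is the sum over the components. All unknowns are smooth in the angles, with every $\norm\cdot_s$ finite.

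The approximate solution is
\[
z_0=(u_0,y_0,j,\cos\xi,0),
\]
where $u_0$ and $y_0$ are given by \eqref{eq:uy} with $\Phi=\cos\xi$ and $A=j$. It is bounded in every $\norm\cdot_s$, uniformly in $\eps$. The map $\cP$ also makes sense at $\eps=0$, with $\cC=S$ and $D=D_0$. There, $\cP_1=\cP_2=0$ is the system \eqref{eq:first}. Lemma \ref{lem:response} and (A3) show that $\cP(z_0)=0$ at $\eps=0$.

The operator $D^{-1}$, acting on mean zero functions, is a Fourier multiplier. At frequencies of size $N$, its symbol is $O(N^\tau)$. The difference between this symbol and that of $D_0^{-1}$ is $O(\eps^2N^{2\tau+1})$ in $\Lip(\cC)$. Hence
\begin{equation}\label{eq:Dinv}
\norm{D^{-1}h}_s\lesssim\norm h_{s+6},\qquad\norm{(D^{-1}-D_0^{-1})h}_s\lesssim\eps^2\norm h_{s+6},
\end{equation}
and $\norm{D^{-1}h}_{H^s(\T^2)}\lesssim\norm h_{H^{s+\tau}(\T^2)}$ for each $j\in\cC$.

Below, $d$ is a fixed integer which we increase finitely many times, and $z$ lies in a small ball $\norm{z-z_0}_d\leq r_0$. For small $\eps$ and $r_0$, the quantities $\eta$, $q$ and $\partial_\psi\Xi$ are bounded below on this ball. A function $B(z)$, or a linear operator $B(z)h$, is called \emph{tame} if, respectively,
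\[
\norm{B(z)}_s\lesssim1+\norm z_{s+d},\qquad\norm{B(z)h}_s\lesssim\norm h_{s+d}+(1+\norm z_{s+d})\norm h_d\qquad\text{for all }s.
\]
Products, derivatives, averages, compositions and inverses of diffeomorphisms satisfy such estimates, as do their differentials, and the estimates are stable under composition \cite[Part II]{Ha}. The same holds for our norms, uniformly in $\cC$, because difference quotients in $j$ obey the product and chain rules.

Every object below, other than the inverse of the operator $T$ in \S\ref{sec:invert}, is obtained by finitely many of these operations and applications of $D^{-1}$. We will use two consequences.
\begin{itemize}
\item[(T1)] Each such object is tame, uniformly in $\eps$.
\item[(T2)] If $\norm{z-z_0}_{s+d}\leq1$, the object differs from its value at $\eps=0$, $z=z_0$ by $O(\eps+\norm{z-z_0}_{s+d})$ in $\norm\cdot_s$. For linear operators, this holds in the operator norm from $\norm\cdot_{s+d}$ to $\norm\cdot_s$. Replacing an integral over $\cC$ by the integral over $S$ adds an error $O(\eps^{\tau-1})$.
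\end{itemize}
Property (T2) follows from the mean value theorem in $(\eps,z)$ for each elementary operation, from \eqref{eq:Dinv}, and from Lemma \ref{lem:measure}. In particular,
\begin{equation}\label{eq:residual}
\norm{\cP(z_0)}_s\lesssim\eps^{\tau-1}.
\end{equation}

The main step is the following proposition. Its proof occupies \S\ref{sec:torus}--\S\ref{sec:invert}.

\begin{proposition}\label{prop:inverse}
There are $d$, $r_0>0$ and $\eps_0>0$ with the following property. Let $0<\eps\leq\eps_0$ and $\norm{z-z_0}_d\leq r_0$. Then $\cP'(z)\dot z=e$ has a unique smooth solution for every smooth $e$ with the symmetries of $\cP$, and
\[
\norm{\dot z}_s\lesssim\norm e_{s+d}+(1+\norm z_{s+d})\norm e_d .
\]
\end{proposition}

\subsection{The response of one torus}\label{sec:torus}

We first solve the three equations that do not couple different tori. For an even function $g(\xi)$, let $\cY g$ be the mean zero solution $Y$ of
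\begin{equation}\label{eq:Y}
\omega Y_\psi+\partial_\theta(\Omega Y)=-\partial_\theta(g\circ\Xi).
\end{equation}
By \eqref{eq:conj}, it is given by
\begin{equation}\label{eq:Yformula}
q\,(\cY g)\circ\Theta=-D^{-1}\partial_\theta(g\circ\Xi\circ\Theta).
\end{equation}

\begin{lemma}\label{lem:torus}
Let $\eps$ and $r_0$ be small. Given $\dot\Phi$ and $e$, the equations $\dot\cP_i=e_i$, $i=1,2,3$, have a unique solution $(\dot u,\dot y,\dot A)$, which is a tame linear function of $(\dot\Phi,e)$. It has the form
\[
\dot y=\cY\dot\Phi+\dot A\,y_1+y_e,\qquad\dot A=\cA\dot\Phi+A_e .
\]
Here $y_1$ is tame, $y_e$ and $A_e$ are tame linear functions of $e$, and
\begin{equation}\label{eq:Asmall}
\norm{\cA\dot\Phi}_0\lesssim(\eps+\norm{z-z_0}_d)\norm{\dot\Phi}_d .
\end{equation}
\end{lemma}

\begin{proof}
The variation of $G$ is $G_I(\dot A+\eps\dot y)+\dot\Phi\circ\Xi$. The terms $\eps G_I\dot y$ cancel in $\dot\cP_2$, and \eqref{eq:defect} gives
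\[
\dot\cP_2=\omega\dot y_\psi+\partial_\theta\big[\Omega\dot y+G_I\dot A+\dot\Phi\circ\Xi+y(\eps\dot\cP_1+\eps^2\dot\cP_3)\big].
\]
So the three equations are equivalent to $\dot\cP_1=e_1$, $\dot\cP_3=e_3$ and
\begin{equation}\label{eq:doty}
\omega\dot y_\psi+\partial_\theta(\Omega\dot y)=e_2-\partial_\theta\big[\dot\Phi\circ\Xi+G_I\dot A+y(\eps e_1+\eps^2e_3)\big].
\end{equation}

For the moment, regard $\dot A$ as given. The right side of \eqref{eq:doty} is odd. By \eqref{eq:conj} and the identity $\avg{\dot y}=\avg{q\,\dot y\circ\Theta}$, there is a unique solution with mean zero. It is even and has the stated form.

The variation $\dot G_I$ of $G_I$ is now known. The equation $\dot\cP_1=e_1$ says that $\dot U=e_1+\dot G_I+c$ for some $c=c(j)$. By \eqref{eq:conj}, this reads
\[
D(\dot u/q)=q^{-1}\big[(e_1+\dot G_I)\circ\Theta+c\big].
\]
The right side is even, and it has mean zero for exactly one $c$. We then obtain a unique odd $\dot u$.

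Substituting $\dot u$ and $\dot y$ into $\dot\cP_3=e_3$ leaves one scalar equation for each $j$,
\[
\Lambda\dot A+\Lambda_1\dot\Phi=\Lambda_2e .
\]
Here $\Lambda\in\Lip(\cC)$, and $\Lambda_1$, $\Lambda_2$ are tame linear maps with values in $\Lip(\cC)$. We compute $\Lambda$ and $\Lambda_1$ at $\eps=0$, $z=z_0$. By \eqref{eq:shift}, solving $\cP_1=\cP_2=0$ at $\eps=0$ gives
\[
\cP_3=\nu(j)-\frac14\sum_m\Phi_m^2\chi_m''(A).
\]
Differentiate this at $A=j$, $\Phi=\cos\xi$. Since $\dot\Phi$ has no first harmonic, we find $\Lambda=-\nu'(j)$ and $\Lambda_1=0$.

By (A2), $|\nu'|$ is bounded below on $S$. Hence (T2) shows that, for small $\eps$ and $r_0$, the element $\Lambda$ has a uniformly bounded inverse in $\Lip(\cC)$. It also gives \eqref{eq:Asmall} for $\cA=-\Lambda^{-1}\Lambda_1$.
\end{proof}

\subsection{Velocity averaging}

By \eqref{eq:Yformula}, the operator $\cY$ loses $1+\tau=2+\frac1{20}$ derivatives. The next lemma shows that passing to the density recovers $\frac1{10}$ of a derivative.

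\begin{lemma}\label{lem:gain}
For small $\eps$ and $r_0$, the following holds uniformly in $j\in\cC$:
\[
\norm{\Xi_*\cY g}_{H^{s+1/10}(\T)}\lesssim\norm g_{H^{s+1+\tau}}+(1+\norm z_{s+d})\norm g_{H^{1+\tau}} .
\]
\end{lemma}

\begin{proof}
Denote the right side by $[g]_s$. We use the Moser estimates
\begin{align*}
\norm{ah}_{H^\varsigma}&\lesssim\norm a_{C^0}\norm h_{H^\varsigma}+\norm a_{C^{\lceil\varsigma\rceil}}\norm h_{L^2},\\
\norm{h\circ\Psi}_{H^\varsigma}&\lesssim\norm h_{H^\varsigma}+\norm\Psi_{C^{\lceil\varsigma\rceil+1}}\norm h_{L^2},
\end{align*}
for real $\varsigma\geq0$ and for diffeomorphisms $\Psi$ that are bounded in $C^1$ together with their inverses. With \eqref{eq:Yformula}, they give
\[
\norm{\cY g}_{H^s}\lesssim[g]_s,\qquad\norm{\cY g}_{L^2}\lesssim\norm g_{H^{1+\tau}}.
\]

Change variables from $(\psi,\theta)$ to $(\xi,\theta)=(\Xi,\theta)$. Let $Z$, $Q$ and $V$ be the functions $\cY g/\Xi_\psi$, $\ -\partial_\theta(g\circ\Xi)/\Xi_\psi$ and $\omega\Xi_\psi+\Omega\Xi_\theta$ in the new variables, and keep the name $\Omega$. Then \eqref{eq:Y} becomes
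\begin{equation}\label{eq:Z}
\partial_\xi(VZ)+\partial_\theta(\Omega Z)=Q .
\end{equation}
Moreover $\Xi_*\cY g=\int Z\,d\theta$ and $\norm Z_{H^s}+\norm Q_{H^s}\lesssim[g]_s$.

We have $V=\omega-k\sqrt{2A}\cos\theta+O(\eps)$ in $C^2$, and $A$ is bounded below. So the circle is a union of four fixed arcs, on each of which either $|V_\theta|\gtrsim1$ or $|V_{\theta\theta}|\gtrsim1$. Consequently,
\begin{equation}\label{eq:sublevel}
\big|\{\theta:\ |V(\xi,\theta)|\leq2\delta\}\big|\lesssim\delta^{1/2}\qquad\text{for all }\xi\text{ and }0<\delta\leq1 .
\end{equation}

We claim that every smooth solution of \eqref{eq:Z}, with any right side $Q$, satisfies
\begin{equation}\label{eq:averaging}
\Big\lVert\int Z\,d\theta\Big\rVert_{H^{1/10}}\lesssim\norm Z_{L^2}+\norm Q_{L^2}.
\end{equation}
Let $\zeta\in C_c^\infty(-2,2)$ equal one on $[-1,1]$, and put $P=(1-\zeta(V/\delta))/V$. Then $|P|+|\nabla P|\lesssim\delta^{-2}$. Split
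\[
\int Z\,d\theta=\int\zeta(V/\delta)Z\,d\theta+\int PVZ\,d\theta=:Z_1+Z_2 .
\]
By \eqref{eq:sublevel} and the Cauchy--Schwarz inequality, $\norm{Z_1}_{L^2}\lesssim\delta^{1/4}\norm Z_{L^2}$. By \eqref{eq:Z} and an integration by parts in $\theta$,
\[
\partial_\xi Z_2=\int\big(P_\xi VZ+P_\theta\Omega Z+PQ\big)\,d\theta ,
\]
so $\norm{Z_2}_{H^1}\lesssim\delta^{-2}(\norm Z_{L^2}+\norm Q_{L^2})$. On the dyadic block of frequencies of size $N$, choose $\delta=N^{-4/9}$. The $L^2$ norm of that block of $\int Z\,d\theta$ is then at most $CN^{-1/9}(\norm Z_{L^2}+\norm Q_{L^2})$. Summing over the blocks proves \eqref{eq:averaging}.

Finally, $\partial_\xi^sZ$ solves \eqref{eq:Z} with right side $\partial_\xi^sQ$ plus commutators. The commutators contain at most $s$ derivatives of $Z$. By interpolation, their $L^2$ norm is bounded by
\[
C\norm Z_{H^s}+C\big(\norm V_{C^{s+1}}+\norm\Omega_{C^{s+1}}\big)\norm Z_{L^2}\lesssim[g]_s .
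\]
Applying \eqref{eq:averaging} to $Z$ and to $\partial_\xi^sZ$ completes the proof.
\end{proof}

\subsection{The self-consistent field}\label{sec:invert}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:inverse}}]
Recall that $\dot\sigma=\Xi_*\dot y+\dot A\,\partial_A\sigma$. Put $\sigma_1=\Xi_*y_1+\partial_A\sigma$ and $\dot w=\dot\kappa_1w_1+\dot\kappa_2w_2$. By Lemma \ref{lem:torus}, the remaining equations $\dot\cP_4=e_4$ and $\dot\cP_5=e_5$ take the form $T(\dot\Phi,\dot\kappa)=\tilde e$. Here $\tilde e$ is a tame linear function of $e$, and
\[
T(\dot\Phi,\dot\kappa)=
\begin{pmatrix}
\displaystyle k^2\dot\Phi''+\beta\int_\cC\Big(w_\kappa\,\Xi_*\cY\dot\Phi+w_\kappa\,(\cA\dot\Phi)\,\sigma_1+\dot w\,\sigma\Big)dj\\[10pt]
\displaystyle 2\pi\int_\cC\big(w_\kappa\,\cA\dot\Phi+\dot w\,A\big)\,dj
\end{pmatrix}.
\]

Let $X^s$ be the space of pairs $(\dot\Phi,\dot\kappa)$, where $\dot\Phi\in H^{s+2+1/10}$ is even and has no harmonics $0$ and $1$. Let $Y^s$ be the product of $\R$ and the even, mean zero functions in $H^{s+1/10}$. The map
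\[
T_1(\dot\Phi,\dot\kappa)=(k^2\dot\Phi''+\dot\kappa_1\cos\xi,\ \dot\kappa_2)
\]
is an isomorphism from $X^s$ to $Y^s$. Fix $s_0$ so large that the $H^{s_0+1+\tau}$ norm controls the norm $\norm{\dot\Phi}_d$ in \eqref{eq:Asmall}. We keep $s_0$ fixed when $d$ is increased below. By Lemma \ref{lem:gain} and (T1), for $s\geq s_0$,
\begin{equation}\label{eq:compact}
\norm{(T-T_1)(\dot\Phi,\dot\kappa)}_{Y^s}\lesssim\norm{\dot\Phi}_{H^{s+1+\tau}}+(1+\norm z_{s+d})\big(\norm{\dot\Phi}_{H^{s_0+1+\tau}}+|\dot\kappa|\big).
\end{equation}
Since $1+\tau=2+\frac1{20}$, the operator $T-T_1$ is compact from $X^s$ to $Y^s$. So $T$ is Fredholm of index zero.

Let $T_0$ be the value of $T$ at $\eps=0$, $z=z_0$. There $\cA=0$, and \eqref{eq:dens} gives
\[
T_0(\dot\Phi,\dot\kappa)=
\begin{pmatrix}
\displaystyle-\sum_{m\geq2}m^2k^2\big(1-L_w(mk,m\omega)\big)\dot\Phi_m\cos m\xi+2\pi\beta\Big(\int_S\dot w\chi\,dj\Big)\cos\xi\\[12pt]
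\displaystyle2\pi\int_S\dot w\,j\,dj
\end{pmatrix}.
\]
By (A3), \eqref{eq:Lm} and \eqref{eq:matrix}, $T_0$ is an isomorphism from $X^{s_0}$ to $Y^{s_0}$. By \eqref{eq:Lm}, it also satisfies \eqref{eq:compact}.

To compare $T$ with $T_0$, split $\dot\Phi$ at frequency $N$. Use \eqref{eq:compact} for the high frequencies, and (T2) for the low frequencies and for $\dot\kappa$. After increasing $d$, we get
\[
\norm{T-T_0}_{X^{s_0}\to Y^{s_0}}\lesssim N^{-1/20}+N^d\big(\eps^{\tau-1}+\norm{z-z_0}_d\big).
\]
Choose $N$ large, and then $\eps_0$ and $r_0$ small. It follows that $T:X^{s_0}\to Y^{s_0}$ has a uniformly bounded inverse.

For $s\geq s_0$, the operator $T$ is then injective on $X^s$, and hence bijective from $X^s$ to $Y^s$. So smooth data give a smooth solution. By \eqref{eq:compact},
\[
\norm{(\dot\Phi,\dot\kappa)}_{X^s}\lesssim\norm{\tilde e}_{Y^s}+\norm{\dot\Phi}_{H^{s+1+\tau}}+(1+\norm z_{s+d})\norm{\tilde e}_{Y^{s_0}} .
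\]
We absorb the middle term by interpolating between $X^s$ and $L^2$. The Sobolev embedding then shows that $(\dot\Phi,\dot\kappa)$ is a tame linear function of $e$. By Lemma \ref{lem:torus}, so is $(\dot u,\dot y,\dot A)$.
\end{proof}

\subsection{Existence and convergence of the waves}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:fixed}}]
We apply Lemma \ref{lem:NM} to the map $x\mapsto\cP(z_0+x)$, with $|\cdot|=\norm\cdot_d$ and with $2d$ in place of $d$. The smoothing operators are smooth even Fourier cutoffs on $u$, $y$ and $\Phi$, and the identity on $A$ and $\kappa$. They preserve the parities and the normalizations. By (T1) and Proposition \ref{prop:inverse}, the hypotheses hold with constants independent of $\eps$. By \eqref{eq:residual}, for all small $\eps$ there is a smooth $z$ such that
\begin{equation}\label{eq:conv}
\cP(z)=0,\qquad\norm{z-z_0}_s\to0\quad\text{as }\eps\to0,\text{ for every }s.
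\end{equation}
By Lemma \ref{lem:reduction}, the function $f^\eps$ defined by \eqref{eq:ansatz} solves \eqref{eq:wave}. It is compactly supported. It is non-negative, because $\kappa\to0$ and $w$ is bounded below on $S$. The convergence of $\Phi^\eps$ is contained in \eqref{eq:conv}.

It remains to study $f^\eps$. Extend $A(j)-j$ and $y$ to all $j\in\R$, linearly across the gaps of $\cC$ and as constants in $j$ beyond its two extreme points. This preserves their bounds. By \eqref{eq:conv}, $\eta-j\to0$ in $W^{1,\infty}(\T^2\times\R)$. So $j\mapsto\eta(\psi,\theta,j)$ has an inverse $I\mapsto\cJ(\psi,\theta,I)$, and $\cJ-I\to0$ in $W^{1,\infty}$. Moreover,
\[
f^\eps=F_\eps(\cJ),\qquad F_\eps(j):=\int_{\cC\cap(j,\infty)}w_\kappa .
\]
Hence $f^\eps$ is Lipschitz in $(\psi,\theta,I)$. It is constant near $v=0$, so it is also Lipschitz in $(\xi,v)$.

The functions $F_\eps'=-w_\kappa\mathbf 1_\cC$ are uniformly bounded, and they converge to $F'=-w$ in $L^p$ by Lemma \ref{lem:measure}. Also, $w$ is continuous outside a finite set. By a change of variables and dominated convergence,
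\begin{equation}\label{eq:comp}
F_\eps'(\cJ')\to-w(I)\ \text{ in }L^p\qquad\text{whenever }\ \cJ'-I\to0\ \text{ in }W^{1,\infty}.
\end{equation}
Since $\nabla f^\eps=F_\eps'(\cJ)\nabla\cJ$, and the supports are uniformly bounded, this gives $f^\eps\to F$ in $W^{1,p}_M$.

Finally, let $\cJ_0(I)$ be the inverse of $j\mapsto A(j)$. We have $A(\cJ)-A(\cJ_0)=-\eps y(\psi,\theta,\cJ)$, and the Lipschitz constant of $A-j$ tends to zero. Therefore $(\cJ-\cJ_0)/\eps$ is bounded. By \eqref{eq:conv} and Lemma \ref{lem:measure}, it converges to $-y_0(\psi,\theta,I)$ uniformly for $I\in S$. Using \eqref{eq:comp},
\[
\frac{f^\eps-F_\eps(\cJ_0)}\eps=\frac{\cJ-\cJ_0}\eps\int_0^1F_\eps'\big(\cJ_0+t(\cJ-\cJ_0)\big)\,dt\ \longrightarrow\ wy_0=h_{w,\omega}\qquad\text{in }L^p_M.
\]
The function $F_\eps(\cJ_0)$ does not depend on $\xi$, and $h_{w,\omega}$ has mean zero in $\xi$. Subtracting the average in $\xi$ gives the last assertion.
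\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
For $i\geq1$, let $(\omega^i,S^i,w^i)$ be given by Lemma \ref{lem:background} with $p=i$ and $\delta=1/i$, and let $F^i(I)=\int_I^\infty w^i$. By H\"older's inequality, $F^i\to\mu$ in every $W^{1,p}_M$. By \eqref{eq:Jsum}, the sum in \eqref{eq:h} and its derivative in $\omega$ are $O(1+\sqrt I)$ for $\omega$ near $b_{n,k}$. Hence $h_{w^i,\omega^i}\to h_{\mu,b_{n,k}}$ in every $L^p_M$.

By Theorem \ref{thm:fixed}, there is a sequence $\eps_i$ decreasing to zero with the following property. For $\eps\leq\eps_i$, the wave associated with the $i$-th triple exists, and it is within $1/i$ of its three limits in the norms $C^i$, $W^{1,p}_M$ and $L^p_M$, for all integers $p,M\leq i$. For $\eps_{i+1}<\eps\leq\eps_i$, we take this wave and set $\omega_\eps=\omega^i$. Non-integer $p$ and $M$ follow by interpolation.
\end{proof}

\appendix

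\section{Identities and estimates for Bessel functions}

We use the Jacobi--Anger expansion \cite{Wa}: for real $x$,
\begin{equation}\label{eq:JA}
e^{ix\sin\theta}=\sum_{l\in\Z}J_l(x)e^{il\theta},\qquad J_{-l}=(-1)^lJ_l .
\end{equation}
Plancherel's identity gives the two equalities below, and the Cauchy--Schwarz inequality then gives the bound:
\begin{equation}\label{eq:Jsum}
\sum_lJ_l(x)^2=1,\qquad\sum_ll^2J_l(x)^2=\frac{x^2}2,\qquad\sum_l|J_l(x)|\lesssim1+|x| .
\end{equation}
The function $J_l^2$ is even and entire, and $J_1(x)^2=x^2/4+O(x^4)$. For $l\geq1$,
\begin{equation}\label{eq:Jbd}
|J_l(\zeta)|\leq\frac{|\zeta/2|^l}{l!}\,e^{|\operatorname{Im}\zeta|}\quad(\zeta\in\mathbb C),\qquad|J_l(x)|\leq l^{-1/3}\quad(x\in\R).
\end{equation}
See \cite{Wa} for the first bound and \cite{La} for the second.

\section{A Nash--Moser lemma}

The following is a standard form of the Nash--Moser theorem; compare \cite{SR}. We give the proof because we need constants that are uniform in $\eps$.

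Let $(X_s)_{s\geq0}$ be Banach spaces with increasing norms, and let $X_\infty=\bigcap_sX_s$. Suppose that there are linear maps $\Pi_N:X_\infty\to X_\infty$, $N\geq1$, such that for $s\leq s'$,
\[
\norm{\Pi_Nx}_{s'}\leq C_{s'}N^{s'-s}\norm x_s,\qquad\norm{x-\Pi_Nx}_s\leq C_{s'}N^{s-s'}\norm x_{s'} .
\]

\begin{lemma}\label{lem:NM}
Let $\cP$ map $\{x\in X_\infty:\norm x_d<r_0\}$ into a space with norm $|\cdot|$, and let it be $C^2$ along segments. Assume that for every $x$ in this set:
\begin{enumerate}
\item $|\cP'(x)h|\leq C\norm h_d$ and $|\cP''(x)[h,h]|\leq C\norm h_d^2$;
\item there is $h\in X_\infty$ with $\cP'(x)h=-\cP(x)$, $\ \norm h_0\leq C|\cP(x)|$, and $\norm h_s\leq C_s(1+\norm x_{s+d})$ for all $s$.
\end{enumerate}
If $|\cP(0)|$ is small enough, then there is $x\in X_\infty$ with $\cP(x)=0$ and $\norm x_s\leq C_s'|\cP(0)|^{1/(4d+2)}$ for all $s$. The threshold and the $C'_s$ depend only on $d$, $r_0$ and the constants above.
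\end{lemma}

\begin{proof}
We may assume $\cP(0)\neq0$. Put $a=4d+2$, $\ N_0=|\cP(0)|^{-1/a}\geq2$, and $N_{i+1}=N_i^{3/2}$. Define $x_0=0$ and $x_{i+1}=x_i+\Pi_{N_i}h_i$, where $h_i$ is given by the second hypothesis at $x_i$. As long as the iteration is defined,
\[
1+\norm{x_{i+1}}_{s+d}\leq C_sN_i^d\,(1+\norm{x_i}_{s+d}).
\]
Since $\prod_{i'<i}N_{i'}\leq N_i^2$ and $C_s^i\lesssim_sN_i$, we obtain
\begin{equation}\label{eq:high}
\norm{h_i}_s\lesssim_sN_i^{2d+1}\qquad\text{for all }s.
\end{equation}

We show by induction that $|\cP(x_i)|\leq N_i^{-a}$. Suppose this holds up to the index $i$. Then the increments so far satisfy $\norm{\Pi_{N_{i'}}h_{i'}}_d\lesssim N_{i'}^{d-a}$, so $x_{i+1}$ stays in the ball if $N_0$ is large. By Taylor's formula and \eqref{eq:high} with $s=9d+5$,
\[
|\cP(x_{i+1})|\lesssim\norm{h_i-\Pi_{N_i}h_i}_d+\norm{\Pi_{N_i}h_i}_d^2\lesssim N_i^{-6d-4}=N_i^{-1}N_{i+1}^{-a}.
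\]
This closes the induction when $N_0$ is large.

For $s\geq1$, split $h_i$ with $\Pi_N$ at $N=N_i^{1/s}$. Use $\norm{h_i}_0\lesssim N_i^{-a}$ for the first part, and \eqref{eq:high} with a large index for the second. This gives $\norm{h_i}_s\lesssim_sN_i^{-1}$. So $x_i$ converges in every $X_s$ to a limit $x$ with $\norm x_s\lesssim_sN_0^{-1}$. By the first hypothesis, $\cP(x)=0$.
\end{proof}

\end{document}
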